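\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\Id}{Id}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title[Stable quasiconformal extension and conformal dimension]{Stable
quasiconformal extension of quasisymmetric maps with applications to
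conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an embedding of an arbitrary subset of $\R^n$ into $\R^n$ is
the restriction of a quasiconformal homeomorphism of $\R^{2n+2}$ if and only
if it is power quasisymmetric. For uniformly perfect sets, the intrinsic
quasisymmetric classification problem is therefore the same as the ambient
quasiconformal classification problem in $\R^{2n+2}$. We deduce that the
conformal Hausdorff, intermediate and box-counting dimensions and the
conformal Assouad spectrum of a bounded, uniformly perfect set are the limits
of their global quasiconformal counterparts as the ambient dimension grows.
For Assouad dimension, equality holds already in $\R^{2n+2}$. The proofs rest
on a quasiconformal unknotting theorem for snowflakes, valid throughout the
range of general position.
\end{abstract}

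\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec:introduction}

There are two natural ways to deform a Euclidean set while keeping control of
its shape at all locations and scales. One may apply a quasiconformal
homeomorphism of the surrounding space, or one may forget the surrounding
space and apply a quasisymmetric homeomorphism of the set itself. Maps of the
first kind are accessible to analysis, and the theory of dimension distortion
is written for them. Maps of the second kind define conformal dimension, and
they are the ones which arise in geometric group theory and dynamics.

Both appear in the work of Fraser and Tyson \cite{FT}. They use distortion
estimates for intermediate dimension to distinguish sets up to ambient
quasiconformal equivalence, and they lower dimensions by quasisymmetric maps,
observing that in some cases the lowering can be carried out by ambient maps.
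See also the survey \cite{Ty}. Every deformation of the first kind restricts
to one of the second kind. In this paper we prove a converse, once some extra
coordinates are made available. Throughout, $\R^n$ is identified with
$\R^n\times\{0\}\subset\R^N$ when $n\le N$.

\subsection{Extension of quasisymmetric maps}

An embedding $f:(X,d)\to(Y,d')$ is \emph{$\eta$-quasisymmetric}, for a
homeomorphism $\eta$ of $[0,\infty)$, if
$$
\frac{d'(f(x),f(y))}{d'(f(x),f(z))}\le
\eta\left(\frac{d(x,y)}{d(x,z)}\right)\qquad\forall\,x,y,z\in X,\ x\ne z.
$$
It is \emph{power quasisymmetric} if one can take
\begin{equation}\label{eq:power}
\eta(t)=C\max\{t^\beta,t^{1/\beta}\},\qquad C\ge1,\quad 0<\beta\le1.
\end{equation}
Quasiconformal homeomorphisms of $\R^N$ are power quasisymmetric, so this
condition is necessary for any quasiconformal extension to exist. It is
automatic for quasisymmetric maps of uniformly perfect spaces, and in
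particular of connected spaces, but not in general \cite{TrV}.

Knots and wild Cantor sets show that extensions need not exist in the
original ambient space. In topology this is remedied by a trick of Klee
\cite{Kl}: a homeomorphism between compact subsets of $\R^n$ extends to
$\R^{2n}$ as a composition of two shears. The same works for bi-Lipschitz
maps, see \cite{AV}. The question of a quasisymmetric counterpart goes back
to V\"ais\"al\"a; see \cite{V98} and \cite{TrV}. Shears are of no use for it,
since $(x,y)\mapsto(x,y+f(x))$ is quasiconformal only when $f$ is Lipschitz.

The positive results known to us restrict either the set or the distortion.
Quasiconformal maps of the whole of $\R^n$ extend to $\R^{n+1}$, by Beurling
and Ahlfors \cite{BA} and Tukia and V\"ais\"al\"a \cite{TV82}. Embeddings
which are close to similarities at all scales extend under various further
hypotheses \cite{TV84,ABT}. Uniformly perfect, uniformly disconnected sets
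can be straightened by ambient maps \cite{McM,Ve21}. Closest to the present
work, Vellis \cite{Ve18} extended quasisymmetric embeddings of relatively
connected subsets of the line to quasisymmetric embeddings of the line, in a
Euclidean space whose dimension depends on the distortion. Our main theorem
has no restriction on the set or on the size of the distortion, and the
number of extra coordinates depends on neither.

\begin{thm}\label{th:main}
Let $E\subset\R^n$, $n\ge1$, and let $f:E\to\R^n$ be a power quasisymmetric
embedding. For every $N\ge2n+2$ there is a $K$-quasiconformal homeomorphism
$F:\R^N\to\R^N$ with $F|_E=f$, where $K$ depends only on $N$ and the
constants in \eqref{eq:power}.

More generally, a quasiconformal extension to $\R^N$ exists whenever
\begin{equation}\label{eq:range}
N\ge2n\qquad\text{and}\qquad N>2\max\{\dim_AE,\dim_Af(E)\}+1.
\end{equation}
\end{thm}

Here $\dim_A$ denotes Assouad dimension. We thus reach Klee's dimension $2n$
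when both sets have Assouad dimension less than $n-\frac12$. We do not know
whether $2n$ suffices for all sets; see Question \ref{q:2n}. The following
consequences are immediate.

\begin{cor}\label{cor:classification}
Two uniformly perfect subsets of $\R^n$ are quasisymmetrically equivalent if
and only if a quasiconformal homeomorphism of $\R^{2n+2}$ carries one onto
the other.
\end{cor}

\begin{cor}\label{cor:planes}
Every quasisymmetric embedding $\R^k\to\R^n$, $1\le k\le n$, is the
restriction of a quasiconformal homeomorphism of $\R^{2n+2}$.
\end{cor}

We derive Theorem \ref{th:main} from an unknotting theorem in which no
coordinates are added. Call $Z\subset\R^N$ a \emph{snowflake} if the
Euclidean metric on $Z$ is comparable to $d^\alpha$ for some metric $d$ on
$Z$ and some $0<\alpha<1$.

\begin{thm}\label{th:unknot}
Let $Z_0,Z_1\subset\R^N$ be snowflakes of Assouad dimension less than
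$(N-1)/2$. Then every power quasisymmetric homeomorphism $Z_0\to Z_1$ extends
to a quasiconformal homeomorphism of $\R^N$.
\end{thm}

This matches the classical range $N\ge2k+2$ in which $k$-dimensional
polyhedra unknot. When $N$ is odd the threshold $(N-1)/2$ cannot be raised;
see Example \ref{ex:link}.

\subsection{Conformal dimension}

Let $\dim$ be one of the following: Hausdorff dimension $\dim_H$, an upper
intermediate dimension $\overline\dim_\theta$, upper box-counting dimension
$\overline\dim_B$, the Assouad spectrum $\dim_A^\theta$, quasi-Assouad
dimension $\dim_{qA}$, or Assouad dimension $\dim_A$. We refer to \cite{FT}
for the definitions. The associated \emph{conformal dimension} of a bounded
set $E\subset\R^n$ is
$$
C\dim E:=\inf\{\dim Y:\text{$Y$ is a metric space quasisymmetrically
equivalent to $E$}\},
$$
and its \emph{global conformal dimension} in $\R^N$, $N\ge\max\{n,2\}$, is
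$$
GC_N\dim E:=\inf\{\dim F(E):\text{$F:\R^N\to\R^N$ is quasiconformal}\}.
$$
Always $C\dim E\le GC_N\dim E$, and the inequality can be strict: a
self-similar Antoine necklace has conformal dimension zero, whereas its
images under homeomorphisms of $\R^3$ have Hausdorff dimension at least one.
Equality is known in cases where both sides can be computed, such as sets of
dimension less than one \cite{Kov} and the Sierpi\'nski gaskets \cite{TW};
see also \cite{MT}. We show that, up to an arbitrarily small amount of
snowflaking, \emph{every} competitor for the conformal dimension of a
uniformly perfect set is produced by an ambient map.

\begin{thm}\label{th:realization}
Let $E\subset\R^n$, let $d'$ be a metric on $E$ which is power
quasisymmetrically equivalent to the Euclidean one, and let $0<\alpha<1$. If
$$
N\ge2n\qquad\text{and}\qquad
N>2\max\bigl\{\dim_AE,\ \alpha^{-1}\dim_A(E,d')\bigr\}+1,
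$$
then there is a quasiconformal homeomorphism $F$ of $\R^N$ such that
$|F(x)-F(y)|$ is comparable to $d'(x,y)^\alpha$ for $x,y\in E$.
\end{thm}

\begin{thm}\label{th:cdim}
Let $E\subset\R^n$ be bounded and uniformly perfect.
\begin{itemize}
\item[(a)] For each of the dimensions listed above,
$\displaystyle\lim_{N\to\infty}GC_N\dim E=C\dim E$.
\item[(b)] If $N\ge2n$ and $N>2\dim_AE+1$, and in particular if $N\ge2n+2$,
then $GC_N\dim_AE=C\dim_AE$.
\end{itemize}
\end{thm}

No knowledge of the value of the conformal dimension is needed. For instance,
the conformal dimension of the Sierpi\'nski carpet is unknown, but it can be
approached using quasiconformal maps of $\R^5$ (Example \ref{ex:carpet}).

\subsection{The method and its sources}

We do not attempt to extend $f$ in one step. Instead we move the set $E$ to
the set $f(E)$ through a bounded number of intermediate positions, using
three kinds of ambient map.

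The first turns a subset of $\R^n$ into a snowflake. It is a product of von
Koch curves; much finer constructions of this type are due to David and Toro
\cite{DT} and Bonk, Heinonen and Rohde \cite{BHR}. The second multiplies the
metric of a snowflake by a prescribed factor which varies slowly with
location and scale. Both are obtained from a Whitney extension of almost
similarities, in the spirit of \cite{TV84,ABT}. Repeated use of the second
move degrades the embedding, and the third move restores it: any two
bi-Lipschitz embeddings of a snowflake are ambiently equivalent in the range
of general position. Here we perturb by sums of bump functions as in
Assouad's theorem \cite{As}. The use of the Lov\'asz local lemma to select
such sums comes from \cite{GKL,NN}, and the idea of avoiding collisions one
scale at a time from \cite{DS}. To reach the threshold $(N-1)/2$ we control,
along with the collisions, the number of near collisions handed on to the
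next block of scales.

It remains to find a route from one metric to the other along which Assouad
dimension does not grow, as otherwise $N$ would depend on the distortion. The
geometric means of the two metrics need not be comparable to metrics. We pass
instead through a third metric which, on each long block of scales, follows
whichever of the two contracts more slowly. Building metrics from such
weights is familiar from \cite{KL,CP}.

\subsection{Outline of the paper}

Section \ref{sec:background} fixes notation and reduces our problems to
finite sets. The first two moves are constructed in section
\ref{sec:similarities} and the third in section \ref{sec:position}. In
section \ref{sec:deform} we join two metrics by a controlled path and follow
this path with ambient maps. Section \ref{sec:proofs} contains the proofs of
the theorems stated above, together with examples, and section
\ref{sec:open} lists some questions.

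\section{Background and notation}\label{sec:background}

The \emph{data} of a statement are the numerical parameters in its
hypotheses: dimensions, exponents, and the constants in distortion,
homogeneity and embedding conditions. We write $A\lesssim B$ if $A\le CB$
with $C$ depending only on the data, and $A\approx B$ if
$A\lesssim B\lesssim A$. Constants never depend on the number of points in a
space. All spaces are assumed to have at least two points, the remaining
cases of our results being trivial.

\subsection{Quasisymmetric and quasiconformal maps}

A homeomorphism $F\in W^{1,N}_{\rm loc}$ of $\R^N$, $N\ge2$, is
\emph{$K$-quasiconformal} if $\|DF\|^N\le K\det DF$ almost everywhere. Two
metrics on a set are \emph{power quasisymmetrically equivalent} if the
identity map between them is power quasisymmetric. We use the following
standard facts; see \cite[Chapters 10 and 11]{H} and \cite{V71}.
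\begin{itemize}
\item[(Q1)] The power quasisymmetric maps, and the quasiconformal
homeomorphisms of $\R^N$, are quantitatively closed under inversion and
composition. Inversion preserves the exponent $\beta$ in \eqref{eq:power}.
\item[(Q2)] Quasisymmetric embeddings of uniformly perfect spaces are power
quasisymmetric, and so are quasiconformal homeomorphisms of $\R^N$.
Quasisymmetric maps preserve boundedness and finiteness of Assouad dimension.
\item[(Q3)] The $K$-quasiconformal homeomorphisms of $\R^N$ which send two
given points to two given distinct points form a compact family under locally
uniform convergence.
\end{itemize}

\subsection{Homogeneous spaces and snowflake embeddings}

For a finite set $S$ in a metric space, $\sep S$ denotes the least distance
between distinct points of $S$. The space is \emph{$(C_0,p)$-homogeneous},
where $C_0\ge1$ and $p>0$, if
$$
\#S\le C_0\left(\frac{\diam S}{\sep S}\right)^p
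$$
for every finite $S$ with at least two points. The Assouad dimension is the
infimum of those $p$ for which this holds with some $C_0$. An \emph{$r$-net}
is a maximal subset whose points have mutual distances at least $r$; every
point of the space is at distance less than $r$ from it. In a
$(C_0,p)$-homogeneous space, a ball of radius $R\ge r$ contains at most
$C_0(2R/r)^p$ points of an $r$-net.

Fix $0<\alpha<1$. For $\varphi:(X,d)\to\R^N$ put
$[\varphi]:=\sup_{x\ne y}|\varphi(x)-\varphi(y)|/d(x,y)^\alpha$. We call
$\varphi$ an \emph{$\alpha$-embedding with constant $L$} if
$$
L^{-1}d(x,y)^\alpha\le|\varphi(x)-\varphi(y)|\le L\,d(x,y)^\alpha
\qquad\forall\,x,y\in X.
$$

\begin{lem}\label{lem:finite}
Let $X$ be a separable metric space.
\begin{itemize}
\item[(a)] If every finite subset of $X$ has an $\alpha$-embedding in $\R^N$
with constant $L$, then so does $X$.
\item[(b)] Let $\varphi_0,\varphi_1:X\to\R^N$ be continuous injections. If
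for every finite $X'\subset X$ there is a $K$-quasiconformal $F$ with
$F\circ\varphi_0=\varphi_1$ on $X'$, then there is one with
$F\circ\varphi_0=\varphi_1$ on $X$.
\end{itemize}
\end{lem}

\begin{proof}
Exhaust a countable dense subset by an increasing sequence of finite sets.
For (a), normalise the embeddings at one point, take a pointwise convergent
subsequence, and extend the limit by continuity. For (b), use (Q3).
\end{proof}

\subsection{Size functions}

The next lemma assigns to each $d$-ball a size with respect to a second
metric, even at scales where the ball has no points apart from its centre.
Compare the extension of power quasisymmetries to hyperbolic cones in
\cite{BS}.

\begin{lem}\label{lem:size}
Let $X$ be finite, and let the identity $(X,d)\to(X,d')$ satisfy
\eqref{eq:power}. There is a function $\sigma:X\times(0,\infty)\to(0,\infty)$
such that
\begin{align}
(r/r')^{1/\beta}\le\sigma(x,r)/\sigma(x,r')&\le(r/r')^\beta
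&&(r\le r'),\label{eq:size1}\\
|\log\sigma(x,r)-\log\sigma(y,r)|&\le d(x,y)/(\beta r),\label{eq:size2}\\
\sigma(x,d(x,y))&\approx d'(x,y)&&(x\ne y).\label{eq:size3}
\end{align}
\end{lem}

We call $\sigma$ the \emph{size function of $d'$ relative to $d$}.

\begin{proof}
Set
$$
\sigma(x,r):=\max_{a\ne b}\ d'(a,b)\Bigl(\frac{R}{d(a,b)}\Bigr)^{\beta}
\Bigl(\frac rR\Bigr)^{1/\beta},\qquad R:=\max\{r,d(x,a),d(a,b)\}.
$$
Each term is a continuous function of $r$ which is piecewise a multiple of
$r^\beta$ or $r^{1/\beta}$. This gives \eqref{eq:size1}. Replacing $x$ by $y$
changes $\log R$ by at most $d(x,y)/r$, which gives \eqref{eq:size2}.

Let $r=d(x,y)$. The term with $(a,b)=(x,y)$ equals $d'(x,y)$. For any other
term, let $S=\{x,y,a,b\}$, so that $R\le\diam_dS\le3R$. Comparing $b$ with a
point of $S$ farthest from $a$, and every point of $S$ with $y$ as seen from
$x$, we obtain
$$
d'(a,b)\lesssim\Bigl(\frac{d(a,b)}R\Bigr)^\beta\diam_{d'}S,\qquad
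\diam_{d'}S\lesssim\Bigl(\frac Rr\Bigr)^{1/\beta}d'(x,y).
$$
Hence that term is $\lesssim d'(x,y)$.
\end{proof}

\section{Almost similarities}\label{sec:similarities}

\subsection{An extension lemma}

\begin{lem}\label{lem:whitney}
For each $N\ge2$ there is $\eps_N>0$ with the following property. Let
$Z\subset\R^N$ be finite and let $g:Z\to\R^N$. For $z\in Z$ and $r>0$ let
$M(z,r)$ be a positive multiple of a matrix in $SO(N)$. Suppose that for some
$\eps\le\eps_N$,
\begin{align}
\|M(z',r')-M(z,r)\|&\le\eps\|M(z,r)\|,\label{eq:as1}\\
|g(z')-g(z)-M(z,r)(z'-z)|&\le\eps r\|M(z,r)\|\label{eq:as2}
\end{align}
whenever $|z-z'|\le r$ and $r/2\le r'\le2r$. Then $g$ extends to a
$2$-quasiconformal homeomorphism of $\R^N$.
\end{lem}

\begin{proof}
Implicit constants depend only on $N$. Applying \eqref{eq:as1} a bounded
number of times, we see that both hypotheses persist, with $\eps$ replaced by
$O(\eps)$, when $|z-z'|\lesssim r$ and $r'\approx r$.

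Take a Whitney decomposition of $\R^N\setminus Z$ into cubes $Q$ of diameter
$d_Q\approx\dist(Q,Z)$, and a smooth partition of unity $(\chi_Q)$ with
$|\nabla\chi_Q|\lesssim1/d_Q$, supported in enlarged cubes $Q^*$ of bounded
overlap \cite[Chapter VI]{St}. Fix $z_0\in Z$. Let $z_Q$ be a point of $Z$
nearest to $Q$ if $d_Q\le\diam Z$, and let $z_Q=z_0$ otherwise. In both cases
$\dist(z_Q,Q)\lesssim d_Q$. Let $r_Q$ be the point of the interval
$[\sep Z,\diam Z]$ nearest to $d_Q$, and put
$$
M_Q:=M(z_Q,r_Q),\qquad P_Q(x):=g(z_Q)+M_Q(x-z_Q),\qquad
G:=\sum_Q\chi_QP_Q.
$$
Near each $z\in Z$ we have $G(x)=g(z)+M(z,\sep Z)(x-z)$, and outside a
compact set $G(x)=g(z_0)+M(z_0,\diam Z)(x-z_0)$. So $G$ extends to a smooth
proper map of $\R^N$ which agrees with $g$ on $Z$.

Suppose that $Q^*$ meets $Q'^*$. Then $d_Q\approx d_{Q'}$ and
$r_Q\approx r_{Q'}$. Either $z_Q=z_{Q'}$, or else
$\sep Z\le|z_Q-z_{Q'}|\lesssim\min\{d_Q,\diam Z\}$ and therefore
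$|z_Q-z_{Q'}|\lesssim r_Q\lesssim d_Q$. In either case
$$
\|M_{Q'}-M_Q\|\lesssim\eps\|M_Q\|,\qquad
|P_{Q'}-P_Q|\lesssim\eps d_Q\|M_Q\|\quad\text{on }Q^*.
$$
On $Q$ we conclude that
$$
DG=\sum_{Q'}\chi_{Q'}M_{Q'}+\sum_{Q'}(P_{Q'}-P_Q)\otimes\nabla\chi_{Q'}
=M_Q+O(\eps\|M_Q\|).
$$
If $\eps_N$ is small, then $0<\|DG\|^N\le2\det DG$ everywhere. A proper local
diffeomorphism of $\R^N$ is a covering map, hence a diffeomorphism.
\end{proof}

\subsection{Turning a Euclidean set into a snowflake}

\begin{prop}\label{prop:koch}
Let $N\ge2n$. There is $\alpha_N<1$ such that, for each
$\alpha\in[\alpha_N,1)$ and each finite $E\subset\R^n$, some
$2$-quasiconformal homeomorphism $G$ of $\R^N$ satisfies
$|G(x)-G(y)|\approx|x-y|^\alpha$ for $x,y\in E$.
\end{prop}

\begin{proof}
Composing with similarities, we may assume that $E\subset[0,1]^n$ and
$\diam E\le1$. Identify $\R^N$ isometrically with $\C^n\times\R^{N-2n}$ so
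that $\R^n$ is the set of real points of $\C^n$.

For a small angle $\omega>0$ let $\lambda=1/(2+2\cos\omega)=:4^{-\alpha}$.
Define piecewise linear maps $\zeta_k:[0,1]\to\C$ as follows. Let
$\zeta_0(x)=x$. If $\zeta_k$ has slope $m$ on a $4$-adic interval of length
$4^{-k}$, let $\zeta_{k+1}$ agree with $\zeta_k$ at the endpoints and have
slopes
$$
4\lambda m,\quad4\lambda me^{i\omega},\quad4\lambda me^{-i\omega},\quad
4\lambda m
$$
on the four quarters. Write $m_k(x)$ for the slope of $\zeta_k$ on such an
interval containing $x$. Then $|m_k|=(4\lambda)^k$ and
$|m_{k+1}(x)/m_k(x)-1|\lesssim\omega$. By induction, the arguments of the
slopes on adjacent intervals differ by at most $2\omega$. Since
$|\zeta_{k+1}-\zeta_k|\lesssim\omega\lambda^k$, the maps $\zeta_k$ converge
to a map $\zeta$, and
\begin{equation}\label{eq:koch}
|m_k(y)-m_k(x)|\lesssim\omega(4\lambda)^k,\qquad
|\zeta(y)-\zeta(x)-m_k(x)(y-x)|\lesssim\omega\lambda^k
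\end{equation}
whenever $|x-y|\le4^{-k}$.

Put $g(x)=(\zeta(x_1),\dots,\zeta(x_n),0)$. Given $r>0$, let $k\ge0$ be
maximal with $4^{-k}\ge\min\{r,1\}$. Let $M(x,r)$ multiply the $j$th complex
coordinate by $m_k(x_j)$ and the remaining real coordinates by
$(4\lambda)^k$. This is $(4\lambda)^k$ times a rotation, and
$\lambda^k\le4r\|M(x,r)\|$. Hence \eqref{eq:as1} and \eqref{eq:as2} hold with
$\eps\lesssim\omega$. For small $\omega$, Lemma \ref{lem:whitney} applies,
and \eqref{eq:as2} with $r=|x-y|$ gives
$|g(x)-g(y)|\approx(4\lambda)^kr\approx r^\alpha$. Finally, $\alpha$ depends
continuously on $\omega$ and increases to $1$ as $\omega\searrow0$.
\end{proof}

\subsection{Changing the metric of a snowflake}

\begin{prop}\label{prop:multiplier}
Given $N\ge2$, $0<\alpha<1$ and $L\ge1$, there is $\eps_1>0$ with the
following property. Let $\varphi$ be an $\alpha$-embedding of a finite space
$(X,\varrho)$ in $\R^N$ with constant $L$. Let
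$\ell:X\times(0,\infty)\to\R$ satisfy
\begin{equation}\label{eq:slow}
|\ell(x,r)-\ell(y,r')|\le\eps\Bigl(\frac{\varrho(x,y)}r+
\Bigl|\log\frac r{r'}\Bigr|\Bigr)
\end{equation}
for all $x,y,r,r'$ and some $\eps\le\eps_1$. Then there is a
$2$-quasiconformal homeomorphism $G$ of $\R^N$ such that
$$
\frac1{2L}\le\frac{|G(\varphi(x))-G(\varphi(y))|}
{e^{\ell(x,\varrho(x,y))}\varrho(x,y)^\alpha}\le2L\qquad\forall\,x\ne y.
$$
\end{prop}

\begin{proof}
For $j\in\Z$ let $r_j=2^{-j}$, and regularise each coordinate $\varphi^i$ of
$\varphi$ by
$$
\varphi_j^i(x):=\min_{y\in X}\bigl(\varphi^i(y)+
r_j^{\alpha-1}\varrho(x,y)\bigr).
$$
This function is $r_j^{\alpha-1}$-Lipschitz, and
$0\le\varphi^i-\varphi^i_j\le\sup_{u\ge0}(Lu^\alpha-r_j^{\alpha-1}u)
\lesssim r_j^\alpha$. The differences $\Delta_j:=\varphi_{j+1}-\varphi_j$
therefore satisfy
$$
|\Delta_j|\lesssim r_j^\alpha,\qquad
|\Delta_j(x)-\Delta_j(y)|\lesssim r_j^{\alpha-1}\varrho(x,y),
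$$
and $\varphi(x)-\varphi(y)=\sum_{j\in\Z}(\Delta_j(x)-\Delta_j(y))$. Fix
$x_0\in X$ and define
$$
\psi(x):=\sum_{j\in\Z}\bigl(e^{\ell(x,r_j)}\Delta_j(x)-
e^{\ell(x_0,r_j)}\Delta_j(x_0)\bigr).
$$
We claim that the series converges and that, whenever $\varrho(x,y)\le r$,
\begin{equation}\label{eq:paraproduct}
|\psi(x)-\psi(y)-\mu(\varphi(x)-\varphi(y))|\lesssim\eps\mu r^\alpha,
\qquad\mu:=e^{\ell(x,r)}.
\end{equation}

The vector on the left is $\sum_j(u_j(x)-u_j(y))$, where
$u_j(w):=(e^{\ell(w,r_j)}-\mu)\Delta_j(w)$. Let
$\tau_j=\max\{r/r_j,r_j/r\}$ and $\delta=\frac12\min\{\alpha,1-\alpha\}$, and
assume that $\eps\le\delta/2$. By \eqref{eq:slow},
$$
|e^{\ell(w,r_j)}-\mu|\lesssim\eps\mu\tau_j^\delta\qquad
\text{for }w\in\{x,y\}.
$$
For $r_j<r$ this gives
$|u_j(x)-u_j(y)|\lesssim\eps\mu r^\alpha\tau_j^{\delta-\alpha}$. For
$r_j\ge r$ we also have
$|e^{\ell(x,r_j)}-e^{\ell(y,r_j)}|\lesssim\eps\mu\tau_j^{\delta-1}$, and so
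$|u_j(x)-u_j(y)|\lesssim\eps\mu r^\alpha\tau_j^{\delta+\alpha-1}$. Both
exponents of $\tau_j$ are negative, and summing over $j$ proves the claim.

Apply Lemma \ref{lem:whitney} with $Z=\varphi(X)$, $g=\psi\circ\varphi^{-1}$
and
$$
M(\varphi(x),t):=e^{\ell(x,(Lt)^{1/\alpha})}\Id.
$$
If $|\varphi(x)-\varphi(y)|\le t$, then $\varrho(x,y)\le(Lt)^{1/\alpha}$.
Thus \eqref{eq:slow} and \eqref{eq:paraproduct} yield \eqref{eq:as1} and
\eqref{eq:as2} with constant $O(\eps)$. For small $\eps_1$ the lemma provides
$G$ with $G\circ\varphi=\psi$, and the stated bounds follow from
\eqref{eq:paraproduct} with $r=\varrho(x,y)$.
\end{proof}

\section{General position for snowflakes}\label{sec:position}

We use the Lov\'asz local lemma in the following form
\cite[Chapter 5]{AS}. If each of finitely many events has probability at most
$P$, if each is mutually independent of all the other events apart from at
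most $D$ of them, and if $eP(D+1)\le1$, then with positive probability none
of them occurs.

\begin{prop}\label{prop:position}
Let $(X,\varrho)$ be finite and $(C_0,p)$-homogeneous, let $0<\alpha<1$, and
suppose that $\alpha(N-1)>2p$. Let $\varphi_0,\varphi_1:X\to\R^N$ satisfy
$[\varphi_0],[\varphi_1]\le H$, and put
$\varphi_t=(1-t)\varphi_0+t\varphi_1$. For each $\tau>0$ there is
$\Pi:X\to\R^N$ with $[\Pi]\le\tau$ and
$$
|(\varphi_t+\Pi)(x)-(\varphi_t+\Pi)(y)|\ge c\,\varrho(x,y)^\alpha
\qquad\forall\,x,y\in X,\ 0\le t\le1,
$$
where $c>0$ depends only on $C_0,p,\alpha,N,H$ and $\tau$.
\end{prop}

\begin{proof}
\emph{Step 1: the form of the perturbation.} By scaling, assume that
$\diam X<1$. For $j\ge0$ let $r_j=2^{-j}$ and let $\cN_j$ be an $r_j$-net.
For $u\in\cN_j$ define
$$
b_{j,u}(x):=\min\bigl\{1,\max\{0,2-\varrho(x,u)/r_j\}\bigr\}.
$$
We shall choose vectors $v_{j,u}$ in the unit ball of $\R^N$ and put
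$$
\Pi_j:=r_j^\alpha\sum_{u\in\cN_j}b_{j,u}v_{j,u},\qquad
\Pi:=\sum_{j\ge0}\Pi_j.
$$
At most $C_04^p$ of the functions $b_{j,u}$ with a given $j$ are nonzero at
any point. So $\Pi_j$ has size $O(r_j^\alpha)$ and Lipschitz constant
$O(r_j^{\alpha-1})$. Consequently there is $C_1=C_1(C_0,p,\alpha)$ such that,
for every choice of the vectors and every $0\le i\le\infty$,
\begin{equation}\label{eq:C1}
\Bigl[\sum_{j<i}\Pi_j\Bigr]\le C_1,\qquad
\sum_{j\ge i}|\Pi_j|\le C_1r_i^\alpha.
\end{equation}
As $C_1$ is independent of $H$, we may multiply $\varphi_0$ and $\varphi_1$
by $C_1/\tau$ and thereby assume that $\tau=C_1$.

\smallskip
\emph{Step 2: close pairs.} For $0\le i\le\infty$ put
$$
D_i(x,y):=\min_{0\le t\le1}\Bigl|\varphi_t(x)-\varphi_t(y)+
\sum_{j<i}(\Pi_j(x)-\Pi_j(y))\Bigr|,
$$
and let $A:=4H+8C_1$. By \eqref{eq:C1}, if $i\le i'\le\infty$ and
$\varrho(x,x'),\varrho(y,y')\le r_i$, then
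\begin{equation}\label{eq:stable}
|D_i(x,y)-D_{i'}(x',y')|\le\tfrac12Ar_i^\alpha.
\end{equation}
Say that $x$ and $y$ are \emph{$i$-close} if $D_i(x,y)\le Ar_i^\alpha$. This
symmetric relation depends only on the vectors $v_{j,u}$ with $j<i$.

Set
$$
\kappa:=\alpha(N-1),\qquad\gamma:=\tfrac12(\kappa-2p)>0,\qquad
\theta:=\gamma/(2p),
$$
and fix an integer $k$ with $k\theta(\kappa-p)>\kappa$. We choose the vectors
in blocks of $m$ consecutive levels, where $\Lambda:=2^m$ is large in terms
of the data. In Steps 2--4, implicit constants do not depend on $\Lambda$.

Let $i$ be a multiple of $m$ and let $i'=i+m$. Suppose that the vectors of
levels $j<i$ have been chosen so that
\begin{itemize}
\item[$(P_i)$] each point of $\cN_i$ is $i$-close to at most $\Lambda^\gamma$
points of $\cN_i$.
\end{itemize}
This holds for $i=0$, because $\cN_0$ is a single point. We will choose the
vectors of levels $i\le j<i'$ so that
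\begin{itemize}
\item[(a)] no two points $x,y\in\cN_{i'}$ with $\varrho(x,y)\ge4r_i$ are
$i'$-close, and
\item[(b)] each $x\in\cN_{i'}$ is $i'$-close to at most $\Lambda^\gamma$
points $y\in\cN_{i'}$ with $\varrho(x,y)<4r_i$.
\end{itemize}
Together these imply $(P_{i'})$, so the construction can continue.

For $x\in\cN_{i'}$ fix a \emph{parent} $\hat x\in\cN_i$ with
$\varrho(x,\hat x)<r_i$. Call a pair $\{x,y\}\subset\cN_{i'}$ a
\emph{candidate} if $\varrho(x,y)\ge4r_i$ and $\hat x,\hat y$ are $i$-close.
We may assume that $\Lambda^{-\alpha}\le\frac12$. Then \eqref{eq:stable}
shows that, however the new vectors are chosen, only candidates can violate
(a). By $(P_i)$ and homogeneity,
\begin{equation}\label{eq:candidates}
\text{each $x\in\cN_{i'}$ belongs to $O(\Lambda^{p+\gamma})$ candidates.}
\end{equation}

\smallskip
\emph{Step 3: probability estimates.} Choose the vectors of levels
$i\le j<i'$ independently and uniformly in the unit ball. Suppose that
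$i\le j<i'$, that $b_{j,u}(y)=1$ and that $b_{j,u}(x)=0$. Once all vectors
other than $v_{j,u}$ are fixed, $x$ and $y$ can be $i'$-close only if
$v_{j,u}$ lies within distance $A(r_{i'}/r_j)^\alpha$ of a certain line.
Therefore
\begin{equation}\label{eq:tube}
\mathbb P\bigl(\text{$x,y$ are $i'$-close}\bigm|
\text{all vectors except $v_{j,u}$}\bigr)\lesssim(r_{i'}/r_j)^\kappa.
\end{equation}
For a candidate $\{x,y\}$, let $\mathcal A_{x,y}$ be the event that $x,y$ are
$i'$-close. Taking $j=i$ and $u=\hat y$ in \eqref{eq:tube} gives
$\mathbb P(\mathcal A_{x,y})\lesssim\Lambda^{-\kappa}$.

For $x\in\cN_{i'}$, let $\mathcal B_x$ be the event that (b) fails at $x$. We
claim that $\mathbb P(\mathcal B_x)\le\Lambda^{-\kappa}$ when $\Lambda$ is
large. Put $y_0=x$. Call a sequence $y_1,\dots,y_k$ in $\cN_{i'}$
\emph{admissible} if, for $1\le h\le k$,
$$
\varrho(y_h,x)<4r_i\qquad\text{and}\qquad
\ell_h:=\dist(y_h,\{y_0,\dots,y_{h-1}\})\ge\Lambda^\theta r_{i'}.
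$$
A ball of radius $\Lambda^\theta r_{i'}$ contains $O(\Lambda^{\gamma/2})$
points of $\cN_{i'}$. So if $\Lambda$ is large and $\mathcal B_x$ occurs, we
can select, one point at a time, an admissible sequence all of whose terms
are $i'$-close to $x$.

Fix an admissible sequence. Define $j_h$ by $4r_{j_h}\le\ell_h<8r_{j_h}$; for
large $\Lambda$ we have $i\le j_h<i'$. Pick $u_h\in\cN_{j_h}$ with
$\varrho(u_h,y_h)<r_{j_h}$. The function $b_{j_h,u_h}$ equals $1$ at $y_h$
and vanishes at $y_0,\dots,y_{h-1}$. In particular $v_{j_h,u_h}$ has no
influence on whether $y_1,\dots,y_{h-1}$ are $i'$-close to $x$. Applying
\eqref{eq:tube} for $h=k,k-1,\dots,1$ in turn, we find that all terms of the
sequence are $i'$-close to $x$ with probability
$$
\lesssim\prod_{h=1}^k(r_{i'}/\ell_h)^\kappa.
$$
Given $y_0,\dots,y_{h-1}$, there are $O((\ell/r_{i'})^p)$ choices of $y_h$
with $\ell\le\ell_h<2\ell$. Summing over dyadic values
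$\ell\ge\Lambda^\theta r_{i'}$ yields
$\sum_{y_h}(r_{i'}/\ell_h)^\kappa\lesssim\Lambda^{-\theta(\kappa-p)}$. Hence
$\mathbb P(\mathcal B_x)\lesssim\Lambda^{-k\theta(\kappa-p)}$, and the claim
follows from the choice of $k$.

\smallskip
\emph{Step 4: the local lemma.} Refer to $x$ and $y$ as the base points of
$\mathcal A_{x,y}$, and to $x$ as the base point of $\mathcal B_x$. Each
event is determined by those random vectors $v_{j,u}$ for which $u$ lies
within $6r_i$ of one of its base points. It is thus mutually independent of
all events whose base points are farther than $12r_i$ from its own. A ball of
radius $12r_i$ contains $O(\Lambda^p)$ points of $\cN_{i'}$, so by
\eqref{eq:candidates} we may take
$$
P\lesssim\Lambda^{-\kappa},\qquad D\lesssim\Lambda^{2p+\gamma}
=\Lambda^{\kappa-\gamma}.
$$
Fix $\Lambda$ so large that $eP(D+1)\le1$. Then some choice of the vectors
avoids all the events, and (a) and (b) hold for this choice.

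\smallskip
\emph{Step 5: conclusion.} Let $x\ne y$, and let $i$ be the least multiple of
$m$ with $6r_i\le\varrho(x,y)$. Then $i\ge m$ and
$\varrho(x,y)<6\Lambda^2r_{i'}$, where $i'=i+m$. Choose $x',y'\in\cN_{i'}$
within $r_{i'}$ of $x,y$ respectively. Since $\varrho(x',y')\ge4r_i$,
property (a) and \eqref{eq:stable} give
$$
D_\infty(x,y)\ge D_{i'}(x',y')-\tfrac12Ar_{i'}^\alpha>
\tfrac12Ar_{i'}^\alpha\ge\tfrac12A(6\Lambda^2)^{-\alpha}\varrho(x,y)^\alpha.
$$
This is the required lower bound.
\end{proof}

\begin{rem}\label{rem:point}
If $\varphi_0=\varphi_1$, the line in Step 3 can be replaced by a point. The
proof then works with $\kappa=\alpha N$, under the weaker assumption
$\alpha N>2p$.
\end{rem}

\begin{cor}\label{cor:position}
Let $(X,\varrho)$ be finite and $(C_0,p)$-homogeneous, let $0<\alpha<1$, and
suppose that $\alpha(N-1)>2p$.
\begin{itemize}
\item[(a)] There is an $\alpha$-embedding of $X$ in $\R^N$ whose constant
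depends only on the data.
\item[(b)] If $\varphi_0,\varphi_1$ are $\alpha$-embeddings of $X$ in $\R^N$
with constant $L$, then $\varphi_1=G\circ\varphi_0$ for a $K$-quasiconformal
homeomorphism $G$ of $\R^N$, where $K$ depends only on the data and $L$.
\end{itemize}
\end{cor}

\begin{proof}
For (a), take $\varphi_0=\varphi_1=0$ in Proposition \ref{prop:position}. For
(b), take $H=L$ and $\tau=1/(2L)$, and consider the polygonal path with
vertices
$$
\varphi_0,\quad\varphi_0+\Pi,\quad\varphi_1+\Pi,\quad\varphi_1.
$$
Every map $\psi$ on this path satisfies
$|\psi(x)-\psi(y)|\ge c'\varrho(x,y)^\alpha$ with $c'=\min\{c,1/(2L)\}$, and
the path has length at most $2L+1$ in the seminorm $[\,\cdot\,]$. Divide it
into a bounded number of steps $\psi\to\psi'$ with $[\psi'-\psi]\le c'/2$.
For each step, $\psi'-\psi=u\circ\psi$ where $u$ is $\frac12$-Lipschitz on
$\psi(X)$. By Kirszbraun's theorem $u$ has a $\frac12$-Lipschitz extension to
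$\R^N$. Then $\Id+u$ is a $3^N$-quasiconformal homeomorphism with
$(\Id+u)\circ\psi=\psi'$. Compose these maps.
\end{proof}

\section{Deforming one metric into another}\label{sec:deform}

\subsection{Domination}

\begin{defn}
Let $(X,d)$ be a metric space and let $q$ be a positive symmetric function on
pairs of distinct points. We say that $q$ \emph{dominates} $d$ if there are
$C\ge1$ and $0<\beta\le1$ such that
\begin{equation}\label{eq:dominate}
C^{-1}t\le\frac{q(x,y)}{q(x,z)}\le Ct^\beta\qquad\text{whenever}\quad
0<t:=\frac{d(x,y)}{d(x,z)}\le1.
\end{equation}
\end{defn}

Informally, $q$ contracts no faster than $d$ as one passes to smaller scales.
Exchanging $y$ and $z$ shows that $q(x,y)/q(x,z)\approx1$ whenever
$t\approx1$.

\begin{lem}\label{lem:chain}
If $q$ dominates $d$, then $q\approx\varrho$ for a metric $\varrho$ on $X$.
This metric dominates $d$ and is power quasisymmetrically equivalent to $d$,
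with constants depending only on those in \eqref{eq:dominate}.
\end{lem}

\begin{proof}
Let $\varrho(x,y)$ be the infimum of $\sum_iq(x_i,x_{i+1})$ over chains
$x=x_0,\dots,x_m=y$ in which consecutive points are distinct. Then $\varrho$
satisfies the triangle inequality and $\varrho\le q$. Put $r=d(x,y)>0$. We
claim that
\begin{equation}\label{eq:link}
q(a,b)\gtrsim q(x,y)\min\{1,d(a,b)/r\}\qquad\text{if }d(x,a)\le r,\ b\ne a.
\end{equation}
Indeed, some $w\in\{x,y\}$ has $r/2\le d(a,w)\le2r$. Then
$q(a,w)\approx q(x,y)$, while \eqref{eq:dominate} gives
$q(a,b)\gtrsim q(a,w)\min\{1,d(a,b)/d(a,w)\}$.

Given a chain, let $j$ be the first index with $d(x,x_j)\ge r$. Summing
\eqref{eq:link} over the first $j$ links shows that
$\sum_iq(x_i,x_{i+1})\gtrsim q(x,y)$. Hence $\varrho\approx q$. The remaining
assertions follow directly from \eqref{eq:dominate}.
\end{proof}

\subsection{A common dominating metric}

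\begin{prop}\label{prop:join}
Let $d_0$ and $d_1$ be power quasisymmetrically equivalent,
$(C_0,s)$-homogeneous metrics on a finite set $X$, and let $p>s$. Then there
is a $(C_0',p)$-homogeneous metric $\varrho$ on $X$ which dominates both
$d_0$ and $d_1$. All constants depend only on the data.
\end{prop}

\begin{proof}
Assume that $\diam_{d_0}X<1$, and let $\sigma$ be the size function of $d_1$
relative to $d_0$, with exponent $\beta$. Let $\Lambda\ge4$ be large; until
it is fixed, implicit constants do not depend on it. For $k\ge0$ put
$r_k=\Lambda^{-k}$ and
$$
\lambda_k(x):=\max\Bigl\{\frac1\Lambda,
\frac{\sigma(x,r_{k+1})}{\sigma(x,r_k)}\Bigr\},\qquad
w_k(x):=\prod_{0\le j<k}\lambda_j(x).
$$
By \eqref{eq:size1}, $\Lambda^{-1}\le\lambda_k\le\Lambda^{-\beta}$. By
\eqref{eq:size2}, if $d_0(x,y)\le2r_k$ then
\begin{equation}\label{eq:harnack}
\Bigl|\log\frac{w_k(x)}{w_k(y)}\Bigr|\le
\sum_{j<k}\frac{2r_k}\beta\Bigl(\frac1{r_j}+\frac1{r_{j+1}}\Bigr)
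\le\frac8\beta.
\end{equation}

\smallskip
\emph{Step 1: a weighted tree.} Let $\cN_k$ be an $r_k$-net in $(X,d_0)$.
Give each $u\in\cN_{k+1}$ a parent $v\in\cN_k$ with $d_0(u,v)<r_k$. This
makes the disjoint union of the nets into a tree, in which we assign to
$u\in\cN_k$ the weight $w_k(u)$. We claim that $\Lambda$ can be fixed so that
\begin{equation}\label{eq:kraft}
\sum_{u\text{ a child of }v}w_{k+1}(u)^p\le w_k(v)^p
\qquad\forall\,k\ge0,\ v\in\cN_k.
\end{equation}

First we show that, for $0<\tau\le1$, only $O(\tau^{-s})$ children $u$ of $v$
have $\lambda_k(u)\ge\tau$. If $\tau\le1/\Lambda$, this holds because there
are $O(\Lambda^s)$ children in all. If $\tau>1/\Lambda$, each such child
satisfies
$\sigma(u,r_{k+1})\ge\tau\sigma(u,r_k)\approx\tau\sigma(v,r_k)$. For two such
children we have $r_{k+1}\le d_0(u,u')\le2r_k$, so Lemma \ref{lem:size} gives
$$
\tau\sigma(v,r_k)\lesssim d_1(u,u')\lesssim\sigma(v,r_k).
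$$
The bound now follows from the homogeneity of $d_1$. Using it together with
\eqref{eq:harnack},
$$
\sum_u\frac{w_{k+1}(u)^p}{w_k(v)^p}\lesssim\sum_u\lambda_k(u)^p
\lesssim\int_0^{\Lambda^{-\beta}}\tau^{p-1-s}\,d\tau
\lesssim\Lambda^{-\beta(p-s)}.
$$
Thus \eqref{eq:kraft} holds for large $\Lambda$. We fix such a value, and
from now on allow constants to depend on it.

\smallskip
\emph{Step 2: the metric.} For $x\ne y$ let $k(x,y)$ be the integer $k\ge0$
with $r_{k+1}<d_0(x,y)\le r_k$, and put
$$
q(x,y):=\max\{w_k(x),w_k(y)\},\qquad k=k(x,y).
$$
Given $x$ and $y,z\ne x$, write $t_i=d_i(x,y)/d_i(x,z)$. Suppose that
$t_0\le1$, so that $k:=k(x,y)\ge m:=k(x,z)$. By \eqref{eq:harnack},
$q(x,y)/q(x,z)$ is comparable to $\prod_{m\le j<k}\lambda_j(x)$. This product
is at most $\Lambda^{-\beta(k-m)}$, and is at least as large as both
$\Lambda^{m-k}$ and $\sigma(x,r_k)/\sigma(x,r_m)$. Hence
\begin{equation}\label{eq:both}
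\max\{t_0,t_1\}\lesssim\frac{q(x,y)}{q(x,z)}\lesssim t_0^\beta
\qquad\text{if }t_0\le1.
\end{equation}
In particular $q$ dominates $d_0$. Suppose instead that $t_1\le1$. Then
$t_0\lesssim t_1^\beta\le1$ by (Q1). If $t_0\le1$, then \eqref{eq:both}
bounds the ratio between constant multiples of $t_1$ and $t_1^{\beta^2}$. If
$t_0>1$, then $t_0$, $t_1$ and the ratio are all comparable to $1$. So $q$
dominates $d_1$ as well. Let $\varrho\approx q$ be the metric provided by
Lemma \ref{lem:chain}.

\smallskip
\emph{Step 3: homogeneity.} Since $X$ is finite, $\cN_k=X$ for all large $k$,
and from then on each point is its own parent. So each $x\in X$ has an
ancestor $u_k(x)\in\cN_k$ at every level, and $d_0(x,u_k(x))\le2r_k$.

Let $S\subset X$ have at least two points. For $x\in S$ let $x^*$ be a
$d_0$-nearest point of $S\setminus\{x\}$, let $k(x)=k(x,x^*)$, and let
$\nu(x)$ be the ancestor of $x$ at level $k(x)+2$. By \eqref{eq:harnack}, the
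weight of $\nu(x)$ is comparable to $q(x,x^*)$, and so is
$\gtrsim\sep_\varrho S$. If $y\in S\setminus\{x\}$, then $\nu(x)$ is not an
ancestor of $y$, for otherwise
$d_0(x,y)\le4r_{k(x)+2}\le r_{k(x)+1}<d_0(x,x^*)$. Thus the vertices $\nu(x)$
are distinct, and none is an ancestor of another.

Let $x_0,y_0$ realise the $d_0$-diameter of $S$ and let $m=k(x_0,y_0)$, so
that $m\le k(x)$ for all $x\in S$. The ancestors $u_m(x)$, $x\in S$, lie
within $3r_m$ of $x_0$. There are therefore $O(1)$ of them, and by
\eqref{eq:harnack} each has weight
$\approx w_m(x_0)\lesssim\diam_\varrho S$. Iterating \eqref{eq:kraft}, the
sum of the $p$th powers of the weights of the $\nu(x)$ is at most the
corresponding sum over these ancestors. We conclude that
$\#S\,(\sep_\varrho S)^p\lesssim(\diam_\varrho S)^p$.
\end{proof}

\subsection{Following the deformation by ambient maps}

\begin{prop}\label{prop:follow}
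Let $d$ and $\varrho$ be metrics on a finite set $X$. Suppose that $\varrho$
dominates $d$ and is $(C_0,p)$-homogeneous, where $\alpha(N-1)>2p$ and
$0<\alpha<1$. Let $\varphi$ and $\psi$ be $\alpha$-embeddings in $\R^N$ of
$(X,d)$ and $(X,\varrho)$ respectively. Then $\psi=G\circ\varphi$ for a
$K$-quasiconformal homeomorphism $G$ of $\R^N$, where $K$ depends only on the
data.
\end{prop}

\begin{proof}
For $0\le\tau\le1$ the function $q_\tau:=d^{1-\tau}\varrho^\tau$ dominates
$d$, with the same constants as $\varrho$. By Lemma \ref{lem:chain} there are
metrics $\varrho_\tau\approx q_\tau$; we take $\varrho_0=d$ and
$\varrho_1=\varrho$. By the same lemma and (Q1), these metrics are all power
quasisymmetrically equivalent, with uniform constants.

They are also uniformly homogeneous with exponent $p$. To see this, let $x,y$
be distinct points of a set $S\subset X$, and let $z\in S$ be $d$-farthest
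from $x$. The upper bound in \eqref{eq:dominate} gives
$\diam_\varrho S\lesssim\varrho(x,z)$, and the lower bound gives
$d(x,y)/d(x,z)\lesssim\varrho(x,y)/\varrho(x,z)$. Therefore
$$
\frac{\sep_{\varrho_\tau}S}{\diam_{\varrho_\tau}S}\lesssim
\frac{q_\tau(x,y)}{q_\tau(x,z)}\lesssim\frac{\varrho(x,y)}{\varrho(x,z)}
\lesssim\frac{\varrho(x,y)}{\diam_\varrho S}.
$$
Minimising over $x,y$ and using the homogeneity of $\varrho$ proves the
assertion. By Corollary \ref{cor:position}(a), each $(X,\varrho_\tau)$ has an
$\alpha$-embedding $\varphi_\tau$ in $\R^N$, with a constant $L$ independent
of $\tau$. Enlarging $L$, we may take $\varphi_0=\varphi$ and
$\varphi_1=\psi$.

Let $0\le\tau<\tau+h\le1$. Let $\sigma$ and $\sigma'$ be the size functions
of $d$ and $\varrho$ relative to $\varrho_\tau$, and put
$$
\ell(x,r):=h\alpha\log\frac{\sigma'(x,r)}{\sigma(x,r)}.
$$
By \eqref{eq:size1} and \eqref{eq:size2}, $\ell$ satisfies \eqref{eq:slow} on
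$(X,\varrho_\tau)$ with $\eps\lesssim h$. Fix $h=1/m$, where the integer $m$
depends only on the data and is so large that Proposition
\ref{prop:multiplier} applies to $\varphi_\tau$ for every $\tau$. We obtain a
$2$-quasiconformal map $G_\tau$ such that, by \eqref{eq:size3},
$$
|G_\tau(\varphi_\tau(x))-G_\tau(\varphi_\tau(y))|\approx
\Bigl(\frac{\varrho(x,y)}{d(x,y)}\Bigr)^{h\alpha}q_\tau(x,y)^\alpha
\approx\varrho_{\tau+h}(x,y)^\alpha.
$$
Thus $G_\tau\circ\varphi_\tau$ and $\varphi_{\tau+h}$ are two
$\alpha$-embeddings of the same space, with controlled constants. By
Corollary \ref{cor:position}(b), a quasiconformal map of controlled
dilatation carries the first to the second. Composing the $2m$ maps obtained
for $\tau=0,h,\dots,1-h$ gives $G$.
\end{proof}

\section{Proofs of the main results and examples}\label{sec:proofs}

\subsection{Proofs of the extension theorems}

The work of the preceding two sections is summarised in the following
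statement.

\begin{thm}\label{th:core}
Let $d_0$ and $d_1$ be power quasisymmetrically equivalent,
$(C_0,s)$-homogeneous metrics on a set $X$. Let $0<\alpha<1$ and
$\alpha(N-1)>2s$. Then $(X,d_0)$ and $(X,d_1)$ admit $\alpha$-embeddings in
$\R^N$. If $\varphi_0$ and $\varphi_1$ are any such embeddings, then
$\varphi_1=F\circ\varphi_0$ for a $K$-quasiconformal homeomorphism $F$ of
$\R^N$, where $K$ depends only on the data.
\end{thm}

\begin{proof}
Homogeneous spaces are separable, so by Lemma \ref{lem:finite} we may assume
that $X$ is finite. The embeddings exist by Corollary \ref{cor:position}(a).
Choose $p>s$ with $\alpha(N-1)>2p$, let $\varrho$ be the metric of
Proposition \ref{prop:join}, and let $\psi$ be an $\alpha$-embedding of
$(X,\varrho)$ given by Corollary \ref{cor:position}(a). Proposition
\ref{prop:follow} provides quasiconformal maps $G_0$ and $G_1$ with
$G_0\circ\varphi_0=\psi=G_1\circ\varphi_1$. Take $F=G_1^{-1}\circ G_0$.
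\end{proof}

\begin{proof}[Proof of Theorem \ref{th:unknot}]
Let $f:Z_0\to Z_1$ be power quasisymmetric. If $d$ is a metric and
$\alpha<\alpha'<1$, then $d^{\alpha/\alpha'}$ is also a metric. So we may
assume that $Z_0$ and $Z_1$ are snowflakes with the same exponent $\alpha$.
There are then metrics $d_0,d_1$ on $Z_0$ for which the inclusion and $f$,
respectively, are $\alpha$-embeddings. These metrics are power
quasisymmetrically equivalent, and their Assouad dimensions
$\alpha\dim_AZ_i$ are less than $\alpha(N-1)/2$. Apply Theorem \ref{th:core}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Assume \eqref{eq:range}. Choose $s<(N-1)/2$ and $C_0$ so that $E$ and $f(E)$
are $(C_0,s)$-homogeneous. When $N\ge2n+2$ we may take $s=n$ and $C_0$
depending only on $n$. Fix $\alpha\in[\alpha_N,1)$ with $\alpha(N-1)>2s$.

Let $E'\subset E$ be finite, with metrics $d_0(x,y)=|x-y|$ and
$d_1(x,y)=|f(x)-f(y)|$. Proposition \ref{prop:koch}, applied to $E'$ and to
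$f(E')$, gives $2$-quasiconformal maps $G_0$ and $G_1$ such that $G_0$ is an
$\alpha$-embedding of $(E',d_0)$ and $G_1\circ f$ is an $\alpha$-embedding of
$(E',d_1)$. By Theorem \ref{th:core} there is a quasiconformal map $F'$ with
$F'\circ G_0=G_1\circ f$ on $E'$. So $G_1^{-1}\circ F'\circ G_0$ agrees with
$f$ on $E'$. Its dilatation is bounded independently of $E'$, and Lemma
\ref{lem:finite}(b) finishes the proof.
\end{proof}

Corollaries \ref{cor:classification} and \ref{cor:planes} follow from Theorem
\ref{th:main} and (Q2).

\subsection{Proofs of the results on conformal dimension}

\begin{proof}[Proof of Theorem \ref{th:realization}]
Choose $s<(N-1)/2$ exceeding both $\dim_AE$ and $\alpha^{-1}\dim_A(E,d')$.
Then choose $\alpha_0\in[\max\{\alpha,\alpha_N\},1)$ with
$\alpha_0(N-1)>2s$. Let $d_0$ be the Euclidean metric and let
$d_1=(d')^{\alpha/\alpha_0}$. These metrics are power quasisymmetrically
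equivalent, and both have Assouad dimension less than $s$. By Theorem
\ref{th:core}, $(E,d_1)$ has an $\alpha_0$-embedding $\varphi$ in $\R^N$, and
$|\varphi(x)-\varphi(y)|\approx d'(x,y)^\alpha$.

For finite $E'\subset E$, Proposition \ref{prop:koch} gives a quasiconformal
map $G_0$ which is an $\alpha_0$-embedding of $(E',d_0)$, and Theorem
\ref{th:core} gives $F'$ with $F'\circ G_0=\varphi$ on $E'$. The dilatations
are bounded independently of $E'$. By Lemma \ref{lem:finite}(b), $\varphi$
extends to a quasiconformal homeomorphism $F$ of $\R^N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cdim}]
By (Q2), $C\dim E\le GC_N\dim E$ for every $N$. For the converse, let
$Y=(E,d')$ be quasisymmetrically equivalent to $E$ through the identity map.
By (Q2), the equivalence is power quasisymmetric, and $Y$ is bounded with
$\dim_AY<\infty$. Each of our dimensions is bi-Lipschitz invariant, and is
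divided by $\alpha$ when the metric is raised to the power $\alpha$. Given
$0<\alpha<1$, Theorem \ref{th:realization} thus shows that
\begin{equation}\label{eq:GC}
GC_N\dim E\le\alpha^{-1}\dim Y
\end{equation}
for all large $N$. Let $N\to\infty$, then let $\alpha\nearrow1$, and take the
infimum over $Y$. This proves (a).

For (b) it is enough to consider spaces $Y$ with $\dim_AY\le\dim_AE$. The
given $N$ then satisfies the hypotheses of Theorem \ref{th:realization} for
all $\alpha$ close to $1$. So \eqref{eq:GC} holds for this $N$ with
$\dim=\dim_A$, and we conclude as before.
\end{proof}

\begin{rem}
Uniform perfectness was used only to know that quasisymmetric maps of $E$ are
power quasisymmetric. For an arbitrary bounded set, the theorem holds with
$C\dim E$ replaced by the infimum of $\dim Y$ over power quasisymmetric
images $Y$ of $E$.
\end{rem}

\subsection{Examples}

\begin{example}\label{ex:link}
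Let $N=2k+1$ with $k\ge1$. We show that Theorem \ref{th:unknot} fails if
$(N-1)/2=k$ is replaced by any larger number. Let $X\subset\R^N$ be the union
of two disjoint round $k$-spheres with linking number one. Let
$\varphi:X\to\R^N$ be the inclusion, and let $\varphi'$ translate the two
spheres into disjoint balls. The space $X$ is homogeneous with exponent $k$,
and $[\varphi]$ and $[\varphi']$ are finite for every $\alpha<1$.

Choose $\alpha<1$ with $\alpha N>2k$. By Remark \ref{rem:point}, and a
passage to the limit as in Lemma \ref{lem:finite}(a), there are maps $\Pi$
and $\Pi'$ of arbitrarily small seminorm, vanishing at a base point, such
that $\varphi+\Pi$ and $\varphi'+\Pi'$ are $\alpha$-embeddings. Their images
are bi-Lipschitz equivalent snowflakes of Assouad dimension $k/\alpha$, which
is as close to $k$ as we like. Uniformly small perturbations preserve linking
numbers, so one image is linked and the other is not. No homeomorphism of
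$\R^N$ carries the first onto the second.
\end{example}

\begin{example}\label{ex:carpet}
Let $S\subset\R^2$ be the standard Sierpi\'nski carpet, for which
$\dim_AS=\log8/\log3<2$. Theorem \ref{th:cdim}(b) applies with $N=5$.
Eriksson-Bique \cite{EB} proved that $C\dim_HS=C\dim_AS$. Hence
$$
C\dim_HS\le GC_5\dim_HS\le GC_5\dim_AS=C\dim_AS=C\dim_HS,
$$
and equality holds throughout. In the same way, if $E\subset\R^n$ is bounded
and uniformly perfect and $C\dim_HE=C\dim_AE$, then all the conformal
dimensions of $E$ considered here coincide with their global versions in
$\R^{2n+2}$.
\end{example}

\begin{example}
A Bedford--McMullen carpet $E$ with more than one point is uniformly perfect;
see \cite{FT}. By Theorem \ref{th:cdim}(a), $E$ fails to be minimal for
conformal Hausdorff, intermediate or box-counting dimension exactly when that
dimension can be lowered by a quasiconformal homeomorphism of some Euclidean
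space containing the plane.
\end{example}

\section{Open questions and further comments}\label{sec:open}

Our proof relies on general position, which cannot by itself move
$n$-dimensional sets past one another in fewer than $2n+2$ dimensions. Klee's
shears do better by keeping the two sets in complementary subspaces.

\begin{ques}\label{q:2n}
Does every power quasisymmetric embedding of a subset of $\R^n$ into $\R^n$
extend to a quasiconformal homeomorphism of $\R^{2n}$?
\end{ques}

The assumption that a set lies in a subspace of half the dimension was needed
only in Proposition \ref{prop:koch}. A positive answer to the next question
would remove the snowflake hypothesis from Theorem \ref{th:unknot}.

\begin{ques}
Let $Z\subset\R^N$ have $\dim_AZ<(N-1)/2$. Is there a quasiconformal
homeomorphism of $\R^N$ which maps $Z$ onto a snowflake of Assouad dimension
less than $(N-1)/2$?
\end{ques}

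In Theorem \ref{th:cdim}(a), a sequence of competitors may have unbounded
Assouad dimension, and this is why we let the ambient dimension grow.

\begin{ques}
For which uniformly perfect sets $E$ is $GC_N\dim_HE=C\dim_HE$ for some
finite $N$? What happens for the intermediate and box-counting dimensions?
\end{ques}

Finally, our extensions depend on many choices and need not respect
composition.

\begin{ques}
Does a uniformly quasisymmetric group of homeomorphisms of a uniformly
perfect set $E\subset\R^n$ extend to a uniformly quasiconformal group acting
on some $\R^N$?
\end{ques}

\end{document}
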